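\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\bt}{\boxtimes}
\newcommand{\ov}{\overline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mean}{Mean}

\begin{document}

\title[Positivity of fusion for unitary VOAs]{Grothendieck-Verdier duality, positivity of fusion, and unitary vertex operator algebras}
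\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69, 18M15, 18M20, 81R10}

\begin{abstract}
Let $V$ be a simple unitary vertex operator algebra (VOA). We do not assume that $V$ is rational, finitely generated, or associated to a conformal net. We show that the canonical invariant form on the tensor product of two unitary $C_1$-cofinite $V$-modules is positive definite. This proves the positivity conjecture of Gui and Tener for all $C_1$-cofinite modules, and it implies that the unitary $C_1$-cofinite modules form a unitary ribbon category.

The proof uses the Grothendieck-Verdier pairing of a module $M$ with its conjugate $\ov{M}$ to make $M\bt\ov{M}$ an algebra acting on every $M\bt N$. The weight zero space of this algebra is a finite-dimensional $C^*$-algebra, and its unit is a limit of positive operators. As applications, we characterize unitarity of a module by conformal weights, and we show that a simple extension of $V$ of CFT type is a unitary VOA if it is unitary and $C_1$-cofinite as a $V$-module.
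\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unitary braided tensor categories describe superselection sectors in low-dimensional quantum field theory, and they are closely tied to subfactors and to link invariants. For a conformal net, unitarity of the representation category is built into the definitions. For a vertex operator algebra (VOA) it is not. Even if a VOA $V$ and two of its modules $M$ and $N$ carry positive definite invariant forms, the construction of the tensor product $M\bt N$ in \cite{HLZ} does not equip it with one.

For strongly rational $V$, Gui \cite{Gui1} found the natural candidate for such a form, and he showed that its positivity makes the unitary modules into a unitary tensor category. Tener \cite{Te1,Te2} wrote this form in a way that makes sense for any unitary VOA and conjectured that it is always positive. The strongly rational case was settled recently in \cite{OA} by constructing a conformal net from $V$.

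Most unitary VOAs are not rational. However, Huang \cite{Hu} has shown that the $C_1$-cofinite modules of an arbitrary VOA form a braided monoidal category. Thus for every unitary VOA one can ask whether the unitary objects of this category are closed under tensor products and form a unitary category. In this paper we answer both questions affirmatively.

Our argument has a parallel in the approach of Creutzig, McRae, Shimizu, and Yadav \cite{CMSY}. They work with the Grothendieck-Verdier pairing $W'\bt W\to V$, which exists before any rigidity is known, and they use an algebra and its modules to carry rigidity from a category where it is known to one where it is not. We use the same pairing to study positivity. Our algebra is $M\bt\ov{M}$, which is not commutative, and its modules are the tensor products $M\bt N$.

\subsection{Unitarity of $M\bt N$ from $M$ and $N$}

Let $V$ be a simple unitary VOA and let $\cC$ be its category of $C_1$-cofinite grading-restricted generalized modules. A unitary module $M\in\cC$ has a conjugate $\ov M$ and an annihilation intertwining operator $\cE_M$ of type $\binom{V}{\ov M\,M}$. If $N\in\cC$ is also unitary, then $M\bt N$ has a canonical invariant sesquilinear form, which we call the \emph{fusion form} (Definition \ref{def:form}). Our main result is Theorem \ref{thm:main} below:

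\begin{theorem}\label{thm:intro-main}
Let $V$ be a simple unitary VOA and let $M$ and $N$ be unitary $C_1$-cofinite $V$-modules. Then the fusion form on $M\bt N$ is positive definite. In particular, $M\bt N$ is a finite direct sum of simple unitary modules. Moreover, for $2^{-1/2}<z<1$, the formula
\begin{equation}\label{eqn:Tener}
(m_1\otimes n_1\mid m_2\otimes n_2)_z=\Big(n_1\,\Big|\,Y_N\big(\cE_M(\ov{e^{-zL_1}z^{-2L_0}m_1},z^{-1}-z)m_2,z\big)n_2\Big)
\end{equation}
defines a positive semidefinite form on $M\otimes N$.
\end{theorem}

Up to the convention used for conjugate modules, \eqref{eqn:Tener} is the form in Tener's conjecture. The proof has the following steps:
\begin{itemize}
\item First, $M$ is rigid with dual $\ov M$ (Proposition \ref{prop:rigid}). So $X=M\bt\ov M$ is a unital algebra that acts faithfully on $M$.
\item Next, we apply the Cauchy-Schwarz inequality in $M$ to the most singular field of $X$. Since $X$ is closed under operator products, this rules out weights of negative real part, as well as Jordan blocks at weight zero (Proposition \ref{prop:weights}). It also shows that the weight zero space $X_{[0]}$ is a $C^*$-algebra (Proposition \ref{prop:Cstar}).
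\item Each $m\in M$ determines an annihilation operator from $M\bt N$ to $N$. As its insertion point approaches the unit circle, positivity of $N$ shows that a certain element $\gamma(m)\in X_{[0]}$ acts positively for the fusion form (Lemma \ref{lem:gamma}).
\item Finally, positivity of $V$ implies that the unit of $X_{[0]}$ lies in the closed convex cone generated by the $\gamma(m)$ (Proposition \ref{prop:cone}). Thus the fusion form itself is positive.
\end{itemize}
These steps involve only three- and four-point functions. From Theorem \ref{thm:intro-main} we obtain the following, which is Theorem \ref{thm:category}:

\begin{theorem}
For any simple unitary VOA $V$, the category $\cC^u$ of unitary $C_1$-cofinite $V$-modules is a semisimple rigid $C^*$-tensor category with unitary braiding. It is a ribbon category with twist $e^{2\pi iL_0}$, and every non-zero object has positive dimension.
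\end{theorem}

The proof also yields a test for unitarity (Corollary \ref{cor:criterion}). Suppose a simple module $M\in\cC$ has a non-degenerate invariant Hermitian form. Then this form is definite if and only if $(M\bt\ov M)_{[0]}$ is one dimensional and all other conformal weights of $M\bt\ov M$ have positive real part.

\subsection{Unitarity of $A$ from $V$}

In \cite{CMSY}, simplicity of an extension $V\subseteq A$ is used to show that $A$ is self-dual as an algebra. Combining that argument with our results and with a theorem of Carpi, Gaudio, Giorgetti, and Hillier \cite{CGGH}, we prove in Theorem \ref{thm:ext}:

\begin{theorem}
Let $V$ be a simple unitary VOA, and let $A$ be a simple VOA of CFT type that contains $V$ as a subalgebra with the same conformal vector. If $A$ is unitary and $C_1$-cofinite as a $V$-module, then $A$ has a unitary VOA structure extending that of $V$.
\end{theorem}

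For strongly rational $V$, this follows from \cite{Gui2,CGGH,OA}.

\subsection{State of the art}

Positivity of fusion was first proved for families of rational VOAs, including affine and lattice VOAs, using energy bounds for intertwining operators \cite{Gui1,Gui3}. Tener \cite{Te2} proved it, also for non-rational VOAs, under hypotheses that tie the modules to representations of a conformal net. The closest earlier result is \cite[Theorem 1.1]{OA}, which covers all strongly rational unitary VOAs. Its proof uses $C_2$-cofiniteness to obtain energy bounds and a net, and then uses normal representations of local von Neumann algebras. Theorem \ref{thm:intro-main} requires no finiteness or analytic hypothesis on $V$.

Rigidity of $\cC$ was proved by McRae \cite{Mc}, building on work of Etingof and Penneys \cite{EP}, when $\cC$ is closed under contragredients. We do not assume this closure, so we adapt their argument in Section \ref{subsec:rigid}. The method of that subsection is theirs, and the new ideas are in Section \ref{sec:pos}. Two of these have older relatives. Comparing leading exponents by the Cauchy-Schwarz inequality recalls Nachtmann's convexity argument \cite{Nac}. Writing the unit as a limit of sums of the $\gamma(m)$ is an analogue of a Pimsner-Popa basis \cite{PP}.

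Tener's conjecture also concerns unitary modules that are not $C_1$-cofinite, for which the tensor product need not be grading restricted. We do not prove it for those modules.

\section{Rigidity of Hermitian modules from Grothendieck-Verdier duality}

In this section, we recall the structure of $\cC$, define the fusion form, and prove the rigidity result that we need. Throughout the paper, $V$ is a simple unitary VOA \cite{DL,CKLW}. In particular, $V=\bigoplus_{n\geq0}V_{(n)}$ with $V_{(0)}=\CC\vac$, and $V\cong V'$. Sesquilinear forms are antilinear in the first variable.

\subsection{$C_1$-cofinite modules}

By a \emph{module} we mean a grading-restricted generalized $V$-module $W=\bigoplus_{h\in\CC}W_{[h]}$, and $\pi_h$ is the projection to $W_{[h]}$. Write $Y_W(a,x)=\sum_k a_{(k)}x^{-k-1}$. Let $C_1(W)$ be the span of the vectors $a_{(-1)}w$ with $a$ of positive weight, and set $d(W)=\dim W/C_1(W)$. Then $\cC$ is the category of modules with $d(W)<\infty$. It contains $V$ and is closed under finite direct sums and quotients. Any $W\in\cC$ is finitely generated. Thus its weights lie in finitely many sets $h+\ZZ_{\geq0}$, and the Jordan blocks of $L_0$ on $W$ have bounded size.

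Intertwining operators may be logarithmic. We evaluate them at positive real numbers using the real logarithm, and we abbreviate $\cY(w,1)$ to $\cY(w)$. We will use the conjugation formulas \cite[Part II, Proposition 3.36]{HLZ}
\begin{align}
y^{L_0}\cY(w,x)y^{-L_0}&=\cY(y^{L_0}w,xy),\label{eqn:L0}\\
e^{-L_1}\cY(w,x)e^{L_1}&=\cY\Big(e^{-(1+x)L_1}(1+x)^{-2L_0}w,\frac{x}{1+x}\Big),\label{eqn:L1}
\end{align}
where the second is an identity of formal series in $x$. The next theorem is due to Huang \cite{Hu}; see \cite[\S3.3]{CKM} for the form of the structure isomorphisms.

\begin{theorem}\label{thm:Huang}
The category $\cC$ is braided monoidal with unit $V$ and twist $\theta=e^{2\pi iL_0}$, and it has the following properties.
\begin{enumerate}
\item There is an intertwining operator $\cY_\bt$ of type $\binom{W_1\bt W_2}{W_1\,W_2}$ whose coefficients span $W_1\bt W_2$. For $W_3\in\cC$, the map $f\mapsto\cY_f=f\circ\cY_\bt$ is a bijection from $\Hom(W_1\bt W_2,W_3)$ to the intertwining operators of type $\binom{W_3}{W_1\,W_2}$.
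\item Matrix coefficients of $\cY_\bt(w_1,x_1)\cY_\bt(w_2,x_2)w_3$ converge absolutely for $x_1>x_2>0$, and those of $\cY_\bt(\cY_\bt(w_1,x_0)w_2,x_2)w_3$ converge absolutely for $x_2>x_0>0$. The associativity isomorphism identifies them when $x_0=x_1-x_2$ and both conditions hold.
\item The unit and braiding isomorphisms satisfy $\cY_{l_W}=Y_W$ and
\[
\cY_{r_W}(w,x)a=e^{xL_{-1}}Y_W(a,-x)w,\qquad \cY_{c}(w_1,x)w_2=e^{xL_{-1}}\cY_\bt(w_2,e^{\pi i}x)w_1 .
\]
\end{enumerate}
\end{theorem}

By (1), $\bt$ preserves surjections. By the $L_{-1}$-derivative property, a morphism out of a double or triple tensor product is determined by the corresponding intertwining operator or product at any one admissible value of the variables. We usually suppress associativity and unit isomorphisms.

The next lemma goes back to Nahm \cite{Nahm} and Miyamoto \cite{Mi}. It shows in particular that the bijection in (1) holds for every module $W_3$.

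\begin{lemma}\label{lem:Nahm}
If $W_1,W_2\in\cC$ and a module $W_3$ is spanned by the coefficients of an intertwining operator $\cY$ of type $\binom{W_3}{W_1\,W_2}$, then $d(W_3)\leq d(W_1)d(W_2)$.
\end{lemma}
\begin{proof}
Let $\varphi\in W_3'$ vanish on $C_1(W_3)$, and set $F(w_1,w_2)=\langle\varphi,\cY(w_1)w_2\rangle$. Then $F$ determines $\varphi$. For $a$ of positive weight, the Jacobi identity gives
\[
F(a_{(-1)}w_1,w_2)=\sum_{k\geq0}F(w_1,a_{(k)}w_2),\qquad F(w_1,a_{(-1)}w_2)=-\sum_{k\geq0}(-1)^kF(a_{(k)}w_1,w_2).
\]
Both identities lower the total weight. By induction, $F$ is determined by its restriction to the product of graded complements of $C_1(W_1)$ and $C_1(W_2)$.
\end{proof}

Symmetries of intertwining operators \cite{FHL,HLZ} give the Grothendieck-Verdier isomorphism \cite{BD,ALSW}
\[
\Hom(W_1\bt W_2,V)\cong\Hom(W_1,W_2'),\qquad W_1,W_2\in\cC,
\]
which is natural in both variables and does not require $W_2'\in\cC$. The \emph{left} and \emph{right radicals} of a pairing $p:W_1\bt W_2\to V$ are the submodules
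\[
\{w_1\mid\cY_p(w_1,x)W_2=0\}\qquad\text{and}\qquad\{w_2\mid\cY_p(W_1,x)w_2=0\}.
\]
They are the kernel of the corresponding map $W_1\to W_2'$ and the annihilator of its image. We call $p$ \emph{perfect} if both are zero. In this case $W_1\cong W_2'$, and for $W\in\cC$, composition with $p$ gives bijections
\begin{equation}\label{eqn:perfect}
\Hom(W,W_1)\cong\Hom(W\bt W_2,V),\qquad\Hom(W,W_2)\cong\Hom(W_1\bt W,V).
\end{equation}

\subsection{Hermitian modules and the fusion form}

Let $\Theta$ be the antilinear PCT involution of $V$ and set $\sigma=(-1)^{L_0}\Theta$. We treat formal variables as real. A sesquilinear form on a module $W$ is \emph{invariant} if
\begin{equation}\label{eqn:inv}
(Y_W(a,x)w_1\mid w_2)=(w_1\mid Y_W(e^{xL_1}x^{-2L_0}\sigma a,x^{-1})w_2).
\end{equation}
A \emph{Hermitian} module is one with a non-degenerate invariant Hermitian form. It is \emph{unitary} if the form is positive definite. The module $V$ is unitary with $(\vac\mid\vac)=1$.

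Let $W^c$ be the conjugate vector space of $W$ with $a$ acting through $\Theta a$, and set $W^\dagger=(W^c)'$. We write $(w\mid\varphi)$ for the sesquilinear pairing of $W$ with $W^\dagger$. Invariant forms on $W$ are the same as module maps $W\to W^\dagger$.

To avoid phases, we use a second model $\ov W$ of the conjugate module. It has the same underlying space as $W^c$, and
\[
Y_{\ov W}(a,x)\ov w=\ov{Y_W(\sigma a,-x)w}.
\]
The map $e^{-\pi iL_0}$ is an isomorphism $\ov W\to W^c$. We have $L_n\ov w=(-1)^n\ov{L_nw}$, $\ov{\ov W}=W$, and $d(\ov W)=d(W)$, and $\ov a\mapsto\sigma a$ identifies $\ov V$ with $V$. If $W$ is Hermitian or unitary, then so is $\ov W$, with $(\ov w_1\mid\ov w_2)=(w_2\mid w_1)$.

An intertwining operator $\cY$ of type $\binom{W_3}{W_1\,W_2}$ has an \emph{adjoint} $\cY^\dagger$ of type $\binom{W_2^\dagger}{\ov W_1\,W_3^\dagger}$, defined by
\begin{equation}\label{eqn:adj}
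(\cY(w_1,x)w_2\mid\varphi)=\big(w_2\,\big|\,\cY^\dagger(\ov{e^{-xL_1}x^{-2L_0}w_1},x^{-1})\varphi\big).
\end{equation}
Indeed, $\cY^\dagger$ is the contragredient intertwining operator $A_0$ of \cite[Part II]{HLZ} applied to the conjugate of $\cY$, composed with $\ov W_1\cong W_1^c$. We write $w^\sharp=\ov{e^{-L_1}w}$, so that $\cY^\dagger(w^\sharp)$ is the adjoint of $\cY(w)$. Note that $w^{\sharp\sharp}=w$ and $\cY^{\dagger\dagger}=\cY$.

For Hermitian $M\in\cC$, the \emph{annihilation operator} is $\cE_M=\cY_{r_M}^\dagger$. Let $e_M:\ov M\bt M\to V$ be the corresponding morphism. Since $\cY_{r_M}(m)\vac=e^{L_{-1}}m$, we get
\begin{equation}\label{eqn:E}
(\vac\mid\cE_M(\ov m_1)m_2)=(e^{L_1}m_1\mid e^{L_1}m_2).
\end{equation}
Thus $e_M$ is perfect.

\begin{definition}\label{def:form}
Let $M,N\in\cC$ be Hermitian, and let $\cY^-=\cY_{e_M\bt\id_N}$, which has type $\binom{N}{\ov M\;\,M\bt N}$. The \emph{fusion form} on $M\bt N$ is the invariant sesquilinear form such that
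\begin{equation}\label{eqn:form}
(w\mid\cY_\bt(m)n)=(\cY^-(m^\sharp)w\mid n)
\end{equation}
for $w\in M\bt N$, $m\in M$, and $n\in N$.
\end{definition}

The fusion form exists because $(\cY^-)^\dagger$ induces a module map $M\bt N\to(M\bt N)^\dagger$. By the definition of $e_M$, the isomorphism $r_M:M\bt V\to M$ takes the fusion form to the given form on $M$.

\subsection{Main result on rigidity}\label{subsec:rigid}

For Hermitian $M\in\cC$, set $X=M\bt\ov M$. Define a left action, a right action, and a multiplication by
\[
\alpha=\id_M\bt e_M:X\bt M\to M,\qquad\beta=e_M\bt\id_{\ov M}:\ov M\bt X\to\ov M,
\]
\[
\mu=\alpha\bt\id_{\ov M}=\id_M\bt\beta:X\bt X\to X.
\]
The following proof adapts \cite{EP,Mc}, using only quotients of objects of $\cC$.

\begin{proposition}\label{prop:rigid}
Let $M\in\cC$ be Hermitian. Then there is a morphism $i_M:V\to X$ such that $(\ov M,e_M,i_M)$ is a dual of $M$. Moreover, if $u\in X$ and $\cY_\alpha(u,x)=0$, then $u=0$.
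\end{proposition}
\begin{proof}
The pairing $p=e_M\circ c_{M,\ov M}:X\to V$ of $M$ with $\ov M$ is perfect. Let $K_l$ and $K_r$ be the left and right radicals of $p\circ\mu:X\bt X\to V$, and let $q_l:X\to Q_l$ and $q_r:X\to Q_r$ be the quotient maps. By \eqref{eqn:perfect} applied to $p$, we have
\[
\alpha=\tilde\alpha\circ(q_l\bt\id_M),\qquad\beta=\tilde\beta\circ(\id_{\ov M}\bt q_r)
\]
for some morphisms $\tilde\alpha$ and $\tilde\beta$. So $\mu$ descends to $\tilde\mu:Q_l\bt Q_r\to X$, and $p\circ\tilde\mu$ is perfect.

We claim that $p(K_r)=0$. Suppose not. Since $V$ is simple, $(p,q_r):X\to V\oplus Q_r$ is then surjective. For $n\geq1$, set $H_n=\Hom(M^{\bt n}\bt\ov M^{\bt n},V)$, and set $H_0=\End(V)$. Let $P$ and $Q$ be the morphisms that apply $p$ and $q_r$ to the two middle factors of $M^{\bt n}\bt\ov M^{\bt n}$, so that $(P,Q)$ is surjective. Let $s_1,\dots,s_{n-1}$ be the braidings of adjacent factors of $\ov M^{\bt n}$, and set $b_k=s_1s_2\cdots s_{k-1}$. The hexagon axiom gives
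\[
(p\bt\id_{\ov M})\circ(\id_M\bt c_{\ov M,\ov M})=\beta\circ c_{X,\ov M},
\]
so $Ps_1$ factors through $Q$. For $k>j$, the braid relations give
\[
b_kb_j^{-1}=(s_j^{-1}\cdots s_2^{-1})\,s_1\,(s_2\cdots s_{k-1}).
\]
The $s_i$ with $i\geq2$ do not involve the two middle factors, so $Pb_kb_j^{-1}$ also factors through $Q$.

Now suppose $\sum_{k=j}^nf_kPb_k=0$ with $f_k\in H_{n-1}$. Composing with $b_j^{-1}$ gives $f_jP+gQ=0$ for some $g$, and hence $f_j=0$. By induction on $j$, all $f_k$ vanish. Thus $\dim H_n\geq n\dim H_{n-1}$, and so $\dim H_n\geq n!$. On the other hand, a non-zero morphism $W\to V$ is surjective, so it induces a non-zero map $W/C_1(W)\to V/C_1(V)=\CC$. Thus $\dim H_n\leq d(M)^{2n}$ by Lemma \ref{lem:Nahm}. This contradiction proves the claim.

By the claim and perfectness of $p\circ\tilde\mu$, there is a morphism $i:V\to Q_l$ such that $p\circ\tilde\mu\circ(i\bt q_r)=p$. We have
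\[
\tilde\mu\circ(i\bt q_r)=\big(\tilde\alpha\circ(i\bt\id_M)\big)\bt\id_{\ov M}.
\]
Since $p$ is perfect, it follows that $\tilde\alpha\circ(i\bt\id_M)=\id_M$, and then that $\tilde\mu\circ(i\bt q_r)=\id_X$. So $q_r$ is injective and $Q_l\cong X'$. Comparing dimensions of weight spaces gives $K_l=0$, which implies the last assertion.

Now $i_M=i$ maps to $X$ and satisfies $(\id_M\bt e_M)\circ(i_M\bt\id_M)=\id_M$. It follows that $g=(e_M\bt\id_{\ov M})\circ(\id_{\ov M}\bt i_M)$ satisfies $e_M\circ(g\bt\id_M)=e_M$, so $g=\id_{\ov M}$.
\end{proof}

\section{Positivity of $M\bt N$ from positivity of $M$, $N$, and $V$}\label{sec:pos}

In this section, we fix a non-zero Hermitian module $M\in\cC$ and keep the notation $X$, $\alpha$, $\mu$. Set $1_X=i_M(\vac)\in X_{[0]}$. Let $\kappa$ be the least real part of a weight of $X$; since $1_X\neq0$, we have $\kappa\leq0$. Let $X_{\min}$ be the sum of the $X_{[h]}$ with $\mathrm{Re}\,h=\kappa$, and let $\pi_{\min}$ be the projection to this finite-dimensional space. Note that $L_1X_{\min}=0$.

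\subsection{Short-distance limits}

We start with two estimates. In both, $\delta$ is some positive number and $t$ tends to $0$ from above.

\begin{lemma}\label{lem:tail}
Let $\xi\in\prod_hX_{[h]}$ and let $\ell$ be a linear functional on $X$. Suppose $F(t)=\sum_h\ell(t^{L_0}\pi_h\xi)$ converges absolutely for $0<t<1$. Then $F$ is real analytic on $(0,1)$, and $F(t)=\ell(t^{L_0}\pi_{\min}\xi)+O(t^{\kappa+\delta})$.
\end{lemma}
\begin{proof}
The term indexed by $h$ is $t^hP_h(\log t)$, where the $P_h$ are polynomials of degree at most some fixed $K$. Given $t_0<1$, the terms are bounded uniformly in $h$ at $K+1$ chosen points of $(t_0,1)$. By interpolation, the coefficients of $P_h$ are $O(t_0^{-\mathrm{Re}\,h})$. Both assertions follow, because the weights lie in finitely many sets $h+\ZZ_{\geq0}$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $\cY_1,\dots,\cY_4$ be intertwining operators among objects of $\cC$ such that $\cY_4$ takes values in $X$ and
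\[
\cY_1(w_1,1+t)\cY_2(w_2,1)=\cY_3(\cY_4(w_1,t)w_2,1)
\]
for all $w_1,w_2$ and $0<t<1$. Let $w_1(t)$ and $w_2(t)$ be polynomials in $t$. Then for any vector $w$ and any $\varphi$ in the contragredient of the target module,
\begin{multline*}
\big\langle\varphi,\cY_1(t^{L_0}w_1(t))(1+t)^{-L_0}\cY_2(t^{L_0}w_2(t))w\big\rangle\\
=\big\langle\varphi,\cY_3\big(t^{L_0}\pi_{\min}\cY_4(w_1(0))w_2(0)\big)w\big\rangle+O(t^{\kappa+\delta}).
\end{multline*}
\end{lemma}
\begin{proof}
By \eqref{eqn:L0} and the hypothesis, the left side equals
\[
\big\langle(1+t)^{-L_0}\varphi,\cY_3\big(t^{L_0}\cY_4((1+t)^{L_0}w_1(t))w_2(t)\big)w\big\rangle.
\]
The vectors $(1+t)^{-L_0}\varphi$, $(1+t)^{L_0}w_1(t)$, and $w_2(t)$ lie in fixed finite-dimensional spaces, and they differ from their values at $t=0$ by $O(t)$. Expand them in bases and apply Lemma \ref{lem:tail} to each term.
\end{proof}

We will see that unitary modules satisfy the following condition:
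\begin{equation}\label{eqn:star}
\kappa=0\quad\text{and}\quad L_0\text{ is diagonalizable on }X_{\min}.
\end{equation}
Under \eqref{eqn:star}, the leading terms in both lemmas are linear combinations of functions $t^{iy}$ with $y$ real. To isolate the term with $y=0$, we use
\[
\Mean F=\lim_{T\to\infty}\frac1T\int_1^TF(e^{-s})\,ds.
\]
This operation preserves non-negativity, and it agrees with $\lim_{t\to0}F(t)$ when that limit exists. Under \eqref{eqn:star}, it replaces $t^{L_0}\pi_{\min}$ by $\pi_0$ in both lemmas and removes the error terms.

For $m\in M$, we now define
\[
\gamma(m)=\pi_0\cY_\bt(m)\ov m\in X_{[0]}.
\]

\begin{lemma}\label{lem:gamma}
Assume \eqref{eqn:star}, and let $N\in\cC$ be unitary. Set $W=M\bt N$ and $\cY_W=\cY_{\alpha\bt\id_N}$, which has type $\binom{W}{X\,W}$. Then for all $m\in M$ and $w\in W$:
\begin{enumerate}
\item $(w\mid\cY_W(\gamma(m))w)\geq0$.
\item If $(w\mid W)=0$, then $\cY_W(\gamma(m))w=0$.
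\end{enumerate}
\end{lemma}
\begin{proof}
Set $m_t=t^{L_0}m$, so that $m_t^\sharp=t^{L_0}\ov{e^{-tL_1}m}$. The product of $\cY_\bt$ with $\cY^-$ and the iterate of $\cY_W$ with $\cY_\bt$ both correspond to the morphism $\id_M\bt e_M\bt\id_N$. So Lemma \ref{lem:short} gives
\begin{equation}\label{eqn:mean}
\Mean\big\langle\varphi,\cY_\bt(m_t)(1+t)^{-L_0}\cY^-(m_t^\sharp)w\big\rangle=\langle\varphi,\cY_W(\gamma(m))w\rangle
\end{equation}
for all $\varphi\in W'$. If $\varphi=(w\mid-)$, then by \eqref{eqn:form} the function on the left is
\[
\sum_h(1+t)^{-h}\,\|\pi_h\cY^-(m_t^\sharp)w\|^2\geq0,
\]
where the norm is that of $N$. This proves (1). If $(w\mid W)=0$, then $\cY^-(m_t^\sharp)w=0$ by \eqref{eqn:form}, and (2) follows from \eqref{eqn:mean}.
\end{proof}

\subsection{The weight zero algebra}

In this subsection, $M$ is unitary, and $H$ is its Hilbert space completion. The adjoint $\cY_\alpha^\dagger$ has type $\binom{M}{\ov X\,M}$. By Proposition \ref{prop:rigid}, every morphism $\ov X\bt M\to M$ has the form $\alpha\circ(j\bt\id_M)$ for a morphism $j:\ov X\to X$. Take the $j$ corresponding to $\cY_\alpha^\dagger$, and set $u^*=j(\ov u)$ for $u\in X_{\min}$. The map $u\mapsto u^*$ is antilinear, commutes with $L_0$, and preserves $X_{\min}$ and $X_{[0]}$. Since $u^\sharp=\ov u$, we have
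\begin{equation}\label{eqn:ustar}
(\cY_\alpha(u)\eta_1\mid\eta_2)=(\eta_1\mid\cY_\alpha(u^*)\eta_2),\qquad\eta_1,\eta_2\in M.
\end{equation}
Also $\alpha\circ(\id_X\bt\alpha)=\alpha\circ(\mu\bt\id_M)$. So Lemma \ref{lem:short} yields
\begin{multline}\label{eqn:square}
\sum_h(1+t)^{-h}\big(\pi_h\cY_\alpha(t^{L_0}u)\eta_1\,\big|\,\pi_h\cY_\alpha(t^{L_0}v)\eta_2\big)\\
=\big(\eta_1\,\big|\,\cY_\alpha(t^{L_0}\pi_{\min}\cY_\mu(u^*)v)\eta_2\big)+O(t^{\kappa+\delta})
\end{multline}
for $u,v\in X_{\min}$. The left side has two factors of $t^{L_0}$, while the right side has only one.

\begin{proposition}\label{prop:weights}
If $M$ is unitary, then \eqref{eqn:star} holds.
\end{proposition}
\begin{proof}
Let $k+1$ be the largest size of a Jordan block of $L_0$ on $X_{\min}$. Choose $u\in X_{[h]}\subseteq X_{\min}$ such that $u_0=(L_0-h)^ku\neq0$. By Proposition \ref{prop:rigid} and \eqref{eqn:L0}, there are homogeneous $\eta,\eta'\in M$ with $(\eta'\mid\cY_\alpha(u_0)\eta)\neq0$. Then for some $C>0$ and all small $t$,
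\[
\big|(\eta'\mid\cY_\alpha(t^{L_0}u)\eta)\big|\geq C\,t^\kappa|\log t|^k.
\]
Take $v=u$ and $\eta_1=\eta_2=\eta$ in \eqref{eqn:square}. All terms on the left are non-negative. By the Cauchy-Schwarz inequality, the term whose weight is that of $\eta'$ is at least a positive multiple of $t^{2\kappa}|\log t|^{2k}$. The right side is $O(t^\kappa|\log t|^k)$. Thus $t^\kappa|\log t|^k$ is bounded as $t\to0$. Since $\kappa\leq0$, this forces $\kappa=0$ and $k=0$.
\end{proof}

For $u,v\in X_{[0]}$, define $uv=\pi_0\cY_\mu(u)v$.

\begin{proposition}\label{prop:Cstar}
For $u\in X_{[0]}$, the map $\cY_\alpha(u)$ extends to a bounded operator $O_u$ on $H$. The linear map $u\mapsto O_u$ is injective, and
\[
O_{1_X}=\id_H,\qquad O_u^*=O_{u^*},\qquad O_uO_v=O_{uv}.
\]
Thus $X_{[0]}$ is a finite-dimensional unital $C^*$-algebra.
\end{proposition}
\begin{proof}
We have $t^{L_0}u=u$ for $u\in X_{[0]}$. When $u=v$ and $\eta_1=\eta_2$, the left side of \eqref{eqn:square} is bounded and increases as $t$ decreases. So $\cY_\alpha(u)$ maps $M$ into $H$. Taking means in \eqref{eqn:square} now gives
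\begin{equation}\label{eqn:product}
(\cY_\alpha(u)\eta_1\mid\cY_\alpha(v)\eta_2)=(\eta_1\mid\cY_\alpha(u^*v)\eta_2).
\end{equation}
Fix any norm $|\cdot|$ on $X_{[0]}$, and choose $C$ such that $|u^*u|\leq C|u|^2$ for all $u$. For a unit vector $\eta\in M$, let $G(\eta)$ be the maximum of $|(\eta\mid\cY_\alpha(u)\eta)|$ over $|u|\leq1$. For such $u$, \eqref{eqn:product} gives
\[
|(\eta\mid\cY_\alpha(u)\eta)|^2\leq\|\cY_\alpha(u)\eta\|^2\leq C\,G(\eta).
\]
Hence $G(\eta)\leq C$, and then $\|\cY_\alpha(u)\eta\|\leq C$. This proves boundedness. Injectivity and $O_{1_X}=\id_H$ follow from Proposition \ref{prop:rigid}. The other two identities follow from \eqref{eqn:ustar} and \eqref{eqn:product}.
\end{proof}

The pairing $e_{\ov M}$ is a morphism $X\to V$. Define a linear functional on $X_{[0]}$ by $\tau(u)=(\vac\mid e_{\ov M}(u))$.

\begin{lemma}\label{lem:trace}
For $v\in X_{[0]}$ and $m\in M$, we have $\tau(v\gamma(m))=(\hat m\mid O_v\hat m)$, where $\hat m=e^{-L_1}m$.
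\end{lemma}
\begin{proof}
For $0<t<1$, consider the convergent product
\[
F(t)=\big(\vac\,\big|\,e_{\ov M}\cY_\mu(v)\,t^{L_0}\cY_\bt(m)\ov m\big)=\big(\vac\,\big|\,e_{\ov M}\cY_\mu(v,t^{-1})\cY_\bt(m,1)\ov m\big).
\]
The two expressions agree by \eqref{eqn:L0}, since $L_0v=0$. By Lemma \ref{lem:tail}, $F$ is real analytic and $\Mean F=\tau(v\gamma(m))$.

Now let $\frac12<t<1$ and set $y=t^{-1}-1$. Since $\mu=\alpha\bt\id_{\ov M}$, associativity and \eqref{eqn:E} for $\ov M$ give
\[
F(t)=\sum_h\big(\vac\,\big|\,\cE_{\ov M}(\pi_h\cY_\alpha(v,y)m)\ov m\big)=\sum_h\big(\hat m\,\big|\,e^{-L_1}\pi_h\cY_\alpha(v,y)m\big).
\]
Since $L_0v=L_1v=0$, \eqref{eqn:L1} shows that this series is the expansion in $y$ of $(\hat m\mid\cY_\alpha(v,\frac{y}{1+y})\hat m)$. The latter is a finite linear combination of real powers of $\frac{y}{1+y}=1-t$, and its expansion converges for $0<y<1$. So
\[
F(t)=(\hat m\mid\cY_\alpha(v,1-t)\hat m)
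\]
on $(\frac12,1)$, and then on $(0,1)$ by analyticity. Letting $t\to0$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:cone}
The unit $1_X$ lies in the closed convex cone $\Gamma\subseteq X_{[0]}$ generated by the elements $\gamma(m)$, $m\in M$.
\end{proposition}
\begin{proof}
Define a linear map $T$ from $X_{[0]}$ to its dual space by $T(u)(v)=\tau(vu)$. By Lemma \ref{lem:trace}, the $T(\gamma(m))$ are exactly the functionals $v\mapsto(\eta\mid O_v\eta)$ with $\eta\in M$. A self-adjoint element on which all of these are non-negative is positive, since $M$ is dense in $H$. By the bipolar theorem, the closed convex cone that they generate is the cone of all positive functionals. In particular, $T$ is surjective and therefore bijective, and $T(\Gamma)$ is the cone of positive functionals.

Next, apply Lemma \ref{lem:gamma}(1) with $N=V$. Since $r_M$ identifies the fusion form with the form on $M$, we get $O_{\gamma(m)}\geq0$ for all $m$. Thus every element of $\Gamma$ is positive in $X_{[0]}$.

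Fix a faithful positive trace $\Tr$ on $X_{[0]}$, and write $\tau(v)=\Tr(\rho v)$ with $\rho\in X_{[0]}$. Then $T(u)(v)=\Tr(u\rho v)$. There is some $u\in\Gamma$ with $T(u)=\Tr$, and it satisfies $u\rho=1_X$. Since $u$ is positive, so is $\rho=u^{-1}$. Thus $T(1_X)=\tau$ is a positive functional, and so $1_X\in\Gamma$.
\end{proof}

\subsection{Main results on positivity}

We can now prove Theorem \ref{thm:intro-main}.

\begin{theorem}\label{thm:main}
If $M,N\in\cC$ are unitary, then the fusion form on $M\bt N$ is positive definite, and $M\bt N$ is a finite direct sum of simple unitary modules. The form \eqref{eqn:Tener} is positive semidefinite for $2^{-1/2}<z<1$.
\end{theorem}
\begin{proof}
Let $W=M\bt N$. By Proposition \ref{prop:weights}, Lemma \ref{lem:gamma} applies. For fixed $w\in W$, the elements $u\in X_{[0]}$ with $(w\mid\cY_W(u)w)\geq0$ form a closed convex cone. It contains every $\gamma(m)$, so it contains $1_X$ by Proposition \ref{prop:cone}. Since $\cY_W(1_X)=\id_W$ by Proposition \ref{prop:rigid}, we get $(w\mid w)\geq0$. Thus the fusion form is Hermitian and positive semidefinite.

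If $(w\mid w)=0$, then $(w\mid W)=0$, so $\cY_W(\gamma(m))w=0$ for all $m$ by Lemma \ref{lem:gamma}(2). Since $1_X$ is in the span of the $\gamma(m)$, we get $w=0$. So $W$ is unitary. Every submodule of $W$ has an orthogonal complement, and $d$ is additive on direct sums and positive on non-zero modules. Hence $W$ is a finite direct sum of simple modules.

Finally, by \eqref{eqn:adj} and \eqref{eqn:form},
\[
\sum_h\big(\pi_h\cY_\bt(m_1,z)n_1\,\big|\,\pi_h\cY_\bt(m_2,z)n_2\big)=\big(n_1\,\big|\,\cY^-(\ov{e^{-zL_1}z^{-2L_0}m_1},z^{-1})\cY_\bt(m_2,z)n_2\big).
\]
For $2^{-1/2}<z<1$, associativity identifies the right side with \eqref{eqn:Tener}. The left side is positive semidefinite.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $M\in\cC$ be simple and Hermitian. Then the form on $M$ is definite if and only if $\dim(M\bt\ov M)_{[0]}=1$ and every non-zero weight of $M\bt\ov M$ has positive real part.
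\end{corollary}
\begin{proof}
If the form is definite, we may assume that it is positive. Then $X$ is unitary, so its weights are non-negative and $L_{-1}X_{[0]}=0$. Hence $X_{[0]}\cong\Hom(V,X)\cong\End(M)=\CC$.

Conversely, the two conditions imply \eqref{eqn:star} and $X_{[0]}=\CC1_X$. The vectors $\pi_0\cY_\bt(m_1)\ov m_2$ span $X_{[0]}$, so by polarization $\gamma(m)=\lambda1_X$ with $\lambda\neq0$ for some $m$. Lemma \ref{lem:gamma}(1) with $N=V$ gives $\lambda(w\mid w)\geq0$ for all $w\in M$. Since the form is Hermitian and non-degenerate, it is definite.
\end{proof}

\section{Consequences for module categories and extensions}

Let $\cC^u$ be the category whose objects are the unitary modules in $\cC$, with their forms, and whose morphisms are all module maps. It is a semisimple $C^*$-category, and we write $f^*$ for the adjoint of a morphism. By Theorem \ref{thm:main}, $\cC^u$ is closed under $\bt$.

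\subsection{Unitary ribbon category structure}

Gui \cite{Gui1} deduced unitarity of the structure isomorphisms from positivity in the rational case. Here we give a proof that applies to $\cC^u$.

For a morphism $f:M\bt N\to P$ in $\cC^u$, let $f^\dagger:\ov M\bt P\to N$ be the morphism corresponding to $\cY_f^\dagger$. For $g:M_1\to M_2$, let $\ov g:\ov M_1\to\ov M_2$ be the conjugate morphism. A morphism into $V$ is determined by its composition with $(\vac\mid-)$. So \eqref{eqn:form} and \eqref{eqn:E} give
\begin{equation}\label{eqn:dagger}
f^\dagger=(e_M\bt\id_N)\circ(\id_{\ov M}\bt f^*),\qquad e_{M_2}\circ(\ov g\bt\id_{M_2})=e_{M_1}\circ(\id_{\ov M_1}\bt g^*).
\end{equation}
Conjugating $\cY_\bt$ and applying skew-symmetry yields a surjective morphism $J:\ov M_2\bt\ov M_1\to\ov{M_1\bt M_2}$ such that
\begin{equation}\label{eqn:J}
J\cY_\bt(\ov m_2,x)\ov m_1=\ov{e^{-xL_{-1}}\cY_\bt(m_1,x)m_2}.
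\end{equation}

\begin{lemma}\label{lem:composite}
Let $g:M_2\bt N\to W$ and $f:M_1\bt W\to P$ be morphisms in $\cC^u$, and regard $k=f\circ(\id_{M_1}\bt g)$ as a morphism $(M_1\bt M_2)\bt N\to P$. Then $k^\dagger\circ(J\bt\id_P)=g^\dagger\circ(\id_{\ov M_2}\bt f^\dagger)$.
\end{lemma}
\begin{proof}
For $0<t<1$, we have $\cY_f(m_1,1+t)\cY_g(m_2,1)=\cY_k(\cY_\bt(m_1,t)m_2,1)$. Set
\[
s=\frac{t}{1+t},\qquad m_1'=e^{-(1+t)L_1}(1+t)^{-2L_0}m_1.
\]
By \eqref{eqn:adj}, the adjoint of the left side is $\cY_g^\dagger(m_2^\sharp,1)\cY_f^\dagger(\ov{m_1'},1-s)$. By \eqref{eqn:L1}, \eqref{eqn:J}, and the $L_{-1}$-derivative property, the adjoint of the right side is
\begin{align*}
\cY_k^\dagger\big(\ov{e^{-L_1}\cY_\bt(m_1,t)m_2},1\big)&=\cY_k^\dagger\big(e^{-sL_{-1}}J\cY_\bt(m_2^\sharp,s)\ov{m_1'},1\big)\\
&=\cY_k^\dagger\big(J\cY_\bt(m_2^\sharp,s)\ov{m_1'},1-s\big)
\end{align*}
as formal series in $t$. By \eqref{eqn:L0}, a matrix coefficient of the last iterate is a finite sum of powers of $1+t$ times convergent series in $\frac{s}{1-s}=t$. So the formal identity is also an identity of functions for small $t$. Since $m_2^\sharp$ and $\ov{m_1'}$ are arbitrary, Theorem \ref{thm:Huang}(2) shows that the two morphisms agree.
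\end{proof}

\begin{theorem}\label{thm:category}
The category $\cC^u$ is a rigid $C^*$-tensor category with unitary braiding. The twist $\theta=e^{2\pi iL_0}$ is a unitary ribbon structure, and $\dim M>0$ for all non-zero $M\in\cC^u$.
\end{theorem}
\begin{proof}
By \eqref{eqn:form} and \eqref{eqn:dagger}, $(\id\bt g)^*=\id\bt g^*$ and $(g\bt\id)^*=g^*\bt\id$. We have seen that $r_M$ is unitary. Under $\ov V\cong V$ we have $\cE_V=Y_V$, so $l_N$ is unitary by \eqref{eqn:inv}. Rigidity is Proposition \ref{prop:rigid}.

For associativity, set $Z=M_1\bt M_2$, and apply Lemma \ref{lem:composite} with $f$ and $g$ identity morphisms. Then $k:Z\bt N\to M_1\bt(M_2\bt N)$ is the associativity isomorphism, and by \eqref{eqn:dagger},
\begin{equation}\label{eqn:assoc}
(e_Z\bt\id_N)\circ(J\bt k^*k)=\varepsilon\bt\id_N,\qquad\varepsilon=e_{M_2}\circ(\id\bt e_{M_1}\bt\id).
\end{equation}
When $N=V$, we have $k=(\id\bt r_{M_2}^{-1})\circ r_Z$, which is unitary. Therefore
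\begin{equation}\label{eqn:nested}
e_Z\circ(J\bt\id_Z)=\varepsilon.
\end{equation}
For general $N$, \eqref{eqn:assoc} and surjectivity of $J$ now give $(e_Z\bt\id_N)\circ(\id\bt k^*k)=e_Z\bt\id_N$. Since $Z$ is rigid, $k^*k=\id$.

For the braiding, \eqref{eqn:J} and Theorem \ref{thm:Huang}(3) show that
\[
\ov{c_{M_1,M_2}}\circ J=J\circ c_{\ov M_1,\ov M_2}^{-1},
\]
since both sides send $\cY_\bt(\ov m_2,x)\ov m_1$ to $\ov{\cY_\bt(m_2,e^{\pi i}x)m_1}$. In any braided category, the dual of $c_{M_1,M_2}$ with respect to the nested evaluations $\varepsilon$ is the braiding of the duals, which here is $c_{\ov M_1,\ov M_2}$. Together with \eqref{eqn:nested}, this gives
\[
e_{M_2\bt M_1}\circ(\ov{c_{M_1,M_2}}\bt c_{M_1,M_2})=e_{M_1\bt M_2}.
\]
By \eqref{eqn:E}, $c_{M_1,M_2}$ is unitary.

Finally, let $M$ be simple with real lowest weight $h$. Then $\theta$ acts on both $M$ and $\ov M$ by $e^{2\pi ih}$, so $\theta$ is a unitary ribbon structure. The space $\Hom(M\bt\ov M,V)$ is one dimensional. For a lowest weight vector $m$, we have $(\vac\mid\cE_M(\ov m,x)m)=x^{-2h}(m\mid m)$, and the same holds with $m$ and $\ov m$ exchanged. It follows that
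\[
e_M\circ c_{M,\ov M}\circ(\theta_M\bt\id_{\ov M})=e_{\ov M}.
\]
Also $(i_M^*)^\dagger=r_{\ov M}$ by \eqref{eqn:dagger} and rigidity, so $i_M^*=r_{\ov M}^\dagger=e_{\ov M}$. Thus $\dim M=i_M^*\circ i_M>0$.
\end{proof}

\subsection{Unitarity for vertex operator algebra extensions}

We use the main theorem of \cite{CGGH} in the following form. Let $(A,\mu_A,\iota_A)$ be an associative unital algebra in a $C^*$-tensor category with simple unit. Assume that $\iota_A$ spans the morphisms from the unit to $A$, and that $\iota_A^*\circ\mu_A$ is the evaluation of a duality of $A$ with itself. Then $A$ is isomorphic to an algebra satisfying the $C^*$-Frobenius relation
\begin{equation}\label{eqn:Frob}
\mu_A^*\circ\mu_A=(\id_A\bt\mu_A)\circ(\mu_A^*\bt\id_A).
\end{equation}

\begin{theorem}\label{thm:ext}
Let $A$ be a simple VOA of CFT type that contains $V$ as a subalgebra with the same conformal vector. If $A$ is unitary and $C_1$-cofinite as a $V$-module, then $A$ has a unitary VOA structure extending that of $V$.
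\end{theorem}
\begin{proof}
Associativity of $Y_A$ makes $A$ an algebra in $\cC^u$ with $\cY_{\mu_A}=Y_A$ (see \cite{HKL}), and $\Hom(V,A)=\CC\iota_A$ because $A_{(0)}=\CC\vac$. We obtain self-duality from simplicity as in \cite[\S4.2]{CMSY}. Namely, $L_1A_{(1)}$ is orthogonal to $\vac$ and hence is zero. So by \cite[Theorem 3.1]{Li}, $A$ has an invariant bilinear form $B$ with $B(\vac,\vac)=1$. It is non-degenerate because $A$ is simple. The functional $(\vac\mid\iota_A^*(-))$ is a non-zero multiple of $B(\vac,-)$, so the pairing $\iota_A^*\circ\mu_A$ is perfect. As $\cC^u$ is rigid, this pairing is an evaluation.

By \cite{CGGH}, we can therefore change the positive $V$-invariant form on $A$ so that \eqref{eqn:Frob} holds. We normalize it so that $(\vac\mid\vac)=1$; it then restricts to the given form on $V$. Composing \eqref{eqn:Frob} with $\iota_A\bt\id_A$ and using \eqref{eqn:dagger}, we get
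\[
\mu_A^\dagger=\mu_A\circ(j\bt\id_A),\qquad j=(e_A\bt\id_A)\circ(\id_{\ov A}\bt(\mu_A^*\circ\iota_A)).
\]
Set $\Theta_Aa=(-1)^{L_0}j(\ov a)$ for $a\in A$. Since $j$ is a $V$-module map, \eqref{eqn:adj} becomes
\begin{equation}\label{eqn:Aunitary}
(Y_A(a,x)b\mid b')=\big(b\,\big|\,Y_A(e^{xL_1}(-x^{-2})^{L_0}\Theta_Aa,x^{-1})b'\big)
\end{equation}
for all $a,b,b'\in A$. This identity determines $\Theta_A$, so $\Theta_A$ extends $\Theta$, and applying it twice gives $\Theta_A^2=\id_A$.

Taking $b=\vac$ in \eqref{eqn:Aunitary} and using the invariance of $B$ shows that $(a\mid b')=B(\Theta_Aa,b')$. Then \eqref{eqn:Aunitary} reads
\[
B(\Theta_AY_A(a,x)b,b')=B(Y_A(\Theta_Aa,x)\Theta_Ab,b').
\]
Thus $\Theta_A$ is an antilinear automorphism, and $A$ is unitary.
\end{proof}

\subsection{Examples}

\begin{example}
Let $U$ be a simple unitary VOA, and let $V\subseteq U$ be a subalgebra that contains the conformal vector and is preserved by the PCT involution. For instance, $V$ could be the fixed points of a compact group of unitary automorphisms. Every unitary $U$-module is an orthogonal direct sum of simple unitary $V$-modules. By Theorem \ref{thm:category}, the $C_1$-cofinite summands generate a unitary ribbon category, whether or not $V$ is rational. In particular, no logarithmic module occurs in their tensor products.
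\end{example}

\begin{example}
The Virasoro VOAs show the scope of our results. At central charge $1$, the unitary modules of lowest weights $n^2/4$, $n\in\ZZ_{\geq0}$, are $C_1$-cofinite, so Theorem \ref{thm:category} applies to this infinite family. At central charge greater than $1$, the simple unitary modules other than $V$ are Verma modules. They are not $C_1$-cofinite, and our theorems do not apply to them.
\end{example}

\end{document}
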